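\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Kc}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Self-diffusion of hard spheres]{Brownian motion and Fick's law for deterministic hard spheres at polynomially small Knudsen number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Brownian motion and Fick's law of self-diffusion from Newton's laws, for a gas of about $N$ hard spheres in equilibrium in any dimension $d\ge2$, with inverse Knudsen number as large as $N^c$. The derivation of Bodineau, Gallagher and Saint-Raymond requires it to be much smaller than $\sqrt{\log\log N}$. The intermediate step is the validity of the linear Boltzmann process for polynomially many mean free times. The proof combines a recursion over time layers and an elementary form of the long bond estimate of Deng, Hani and Ma with a shadowing theorem, which shows that a polynomially small kick can be given to the gas without changing its statistics.
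\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Self-diffusion and Hilbert's sixth problem}
Colour some of the molecules of a gas in equilibrium. Kinetic theory predicts that each of them performs a Brownian motion, and that the density of colour obeys Fick's law, that is, the heat equation. Deducing this from Newton's equations is one of the basic cases of Hilbert's sixth problem; see Lebowitz--Spohn \cite{LS82}.

The expected derivation has two steps. One first replaces the motion of a tagged particle by the jump process of the linear Boltzmann equation, and then takes the diffusive limit of this process. The second step is classical, and the difficulty is the time scale needed in the first. For $N$ spheres in a unit box, the inverse Knudsen number is $\alpha=N\cdot(\text{diameter})^{d-1}$, and a particle crosses the box after about $\alpha^2$ collisions. Along a family of gases of fixed density, $\alpha$ is a power of $N$.

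Building on Lanford's theorem \cite{Lan75}, van Beijeren, Lanford, Lebowitz and Spohn \cite{BLLS80} justified the linear Boltzmann equation for any fixed number of mean free times. Bodineau, Gallagher and Saint-Raymond \cite{BGS16} made this quantitative and obtained Brownian motion for $\alpha\ll\sqrt{\log\log N}$. Theirs is the work closest to the present paper. Foug\`eres \cite{Fou24,Fou26} greatly improved the convergence rate, for a number of mean free times up to $(\log\log N)^a$ with $a<3/4$. For the nonlinear equation, Deng, Hani and Ma \cite{DHM24,DHM25} reached the full lifespan of the regular solution, under a restriction that is again a power of $\log\log N$. Other potentials, higher dimensional tori and fluctuations are treated in \cite{DJW26,Hua26,OAI26}. Polynomial times are known when the tagged particle moves among fixed Poisson scatterers \cite{LT20,MW25}; see also \cite{MS24} for a background that does not interact with itself.

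The interacting gas presents an obstruction that these simpler models lack. The number of particles able to influence a given one grows exponentially in time, and becomes comparable to the number of particles within a mean free path after $O(\log N)$ collisions. From then on the collision history is no longer close to a tree. In this paper we pass this threshold and reach $\alpha\le N^c$, with no noise in the dynamics. The results are as follows.
\begin{itemize}
\item {\bf Theorem \ref{th1}: the linear Boltzmann process for polynomial times.} Finitely many tagged particles behave as independent linear Boltzmann processes for a number of mean free times that is a negative power of the volume fraction.
\item {\bf Theorem \ref{th2}: Brownian motion.} If $1\ll\alpha\le N^c$, their rescaled trajectories converge to independent Brownian motions.
\item {\bf Theorem \ref{th3}: Fick's law.} In the same regime, the empirical distribution of all trajectories in one realization of the gas converges to the Wiener measure. In particular the density of colour solves the heat equation.
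\end{itemize}

\subsection{From Newton to linear Boltzmann}
We use units in which the mean free path and the temperature are of order one.

\subsubsection{The dynamics and the ensemble}
Fix $d\ge2$, a side length $L\ge1$ and a small diameter $\eps>0$. Let $\T=\R^d/L\Z^d$, and let $|x|$ be the distance from $x\in\T$ to $0$. A point with $|x|<1/2$ is identified with its shortest representative in $\R^d$.

\begin{definition}[Hard spheres]
A \textbf{state} is a point $z=(x,v)\in\T\times\R^d$. A finite configuration of states is \textbf{admissible} if all distances between positions exceed $\eps$. Particles move along straight lines until two of them are at distance $\eps$. If $\omega$ is the unit vector joining their centres, their velocities $v,w$ are then replaced by
\begin{equation}\label{eq.coll}
v^*=v-((v-w)\cdot\omega)\omega,\qquad w^*=w+((v-w)\cdot\omega)\omega.
\end{equation}
The resulting flow is denoted by $\Phi_t$.
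\end{definition}

\begin{proposition}[\cite{Ale75}]\label{prop.alex}
Outside a Lebesgue null set of admissible configurations, the flow is defined for all real times, with finitely many collisions in bounded intervals, each binary and non-grazing. It preserves Lebesgue measure and kinetic energy.
\end{proposition}

\begin{definition}[The equilibrium ensembles]
Let $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$, and put
\[
m(dz)=\eps^{1-d}M(v)\,dx\,dv,\qquad \pi(dz)=L^{-d}M(v)\,dx\,dv,\qquad \bar N=\eps^{1-d}L^d.
\]
The grand canonical measure $\Pb$ is the law of a Poisson process $B$ of intensity $m$, conditioned to be admissible. The measure $\Pb_k$ is the law of $(z_1,\dots,z_k,B)$ under $\pi^{\otimes k}\otimes\Pb$, conditioned on $B\cup\{z_1,\dots,z_k\}$ being admissible. We call $z_1,\dots,z_k$ the \textbf{tagged particles} and write $z_i(t)$ for their evolution. The expectations are $\E$ and $\E_k$.
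\end{definition}

Both measures are invariant under the flow. The definition of $\Pb$ gives the Georgii--Nguyen--Zessin identity \cite{NZ79}: for $\Psi\ge0$ vanishing on non-admissible configurations,
\begin{equation}\label{eq.gnz}
\E\sum_{\substack{y_1,\dots,y_j\in B\\ \text{distinct}}}\Psi(y_1,\dots,y_j;B)=\int\E\,\Psi\big(y_1,\dots,y_j;B\cup\{y_1,\dots,y_j\}\big)\,m(dy_1)\cdots m(dy_j).
\end{equation}
In particular the $j$-point correlation measure of $B$ is at most $m^{\otimes j}$. So a given state fails to be admissible together with $B$ with probability $O(\eps)$, and $\Pb_k$ is within $O_k(\eps)$ of $\pi^{\otimes k}\otimes\Pb$ in total variation. The volume fraction is of order $\eps$ and the mean number of particles is $(1+O(\eps))\bar N$.

\subsubsection{The limiting process}
\begin{definition}[The linear Boltzmann process]
This is the Markov process $\bar z=(\bar x,\bar v)$ in which $\bar x$ moves with velocity $\bar v$, and $\bar v$ jumps from $v$ to $v^*$ at rate $M(w)((v-w)\cdot\omega)_+\,d\omega\,dw$. The total rate $\nu(v)$ satisfies $c\le\nu(v)\le C(1+|v|)$. We write $\bar\E_z$ for the expectation starting from $z$, and $\bar\E$ for the expectation starting from the invariant measure $\pi$.
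\end{definition}

\subsubsection{Main result 1}
\begin{mainthm}\label{th1}
For every $d\ge2$ there is $\theta=\theta(d)\in(0,1/2)$ with the following property. Fix integers $A,k\ge1$, and let $\eps$ be small enough depending on $(d,A,k)$. Let $1\le L\le\eps^{-A}$, $s\in[1/2,1]$ and $n\ge1$. Let $\phi_{i,j}$, for $1\le i\le k$ and $0\le j\le n$, be complex functions on $\T\times\R^d$, bounded by $1$ and with Lipschitz constants at most $\eps^{-A}$. Then
\begin{equation}\label{eq.main}
\bigg|\E_k\prod_{i=1}^k\prod_{j=0}^n\phi_{i,j}(z_i(js))-\prod_{i=1}^k\bar\E\prod_{j=0}^n\phi_{i,j}(\bar z(js))\bigg|\le n\,\eps^\theta.
\end{equation}
\end{mainthm}

\begin{remark}
(1) The factor $\phi_{1,0}$ can be used to prescribe the initial law of a tagged particle. Keeping only one further factor, we find that its law at time $t\ge1/2$ is given by the linear Boltzmann equation up to an error $O(t\eps^\theta)$, when tested against functions as in the theorem.

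(2) The exponent $\theta$ is small and we do not optimize it. The volume fraction still tends to zero, so the problem at fixed density remains open. We work in the grand canonical ensemble and with Lipschitz observables, whereas \cite{BGS16} uses the canonical ensemble and obtains $L^\infty$ bounds on its shorter time scale.
\end{remark}

\subsection{From Newton to Brownian motion and Fick's law}
Dividing lengths and times by $L$ gives a gas in the unit torus, with diameter $\eps/L$ and inverse Knudsen number $\alpha=\bar N(\eps/L)^{d-1}=L$. We consider the limit
\begin{equation}\label{eq.regime}
\eps\to0,\qquad L\to\infty,\qquad L^2\eps^\theta\to0.
\end{equation}
The last condition holds whenever $\alpha\le\bar N^{\theta/(6d)}$, since this implies $L\le\eps^{-\theta/5}$. For a particle with trajectory $x(\cdot)$, set $\Xi(t)=L^{-1}x(L^2t)\in\R^d/\Z^d$.

\subsubsection{Main result 2: Brownian motion}
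The diffusive limit of the jump process is known.

\begin{proposition}[\cite{BGS16,KLO12}]\label{prop.clt}
Let $-\mathcal L$ be the generator of $\bar v$, and $\kappa=d^{-1}\int v\cdot\mathcal L^{-1}v\,M(v)\,dv\in(0,\infty)$. Let $\mathsf W$ be the Brownian motion on $\R^d/\Z^d$ with generator $\kappa\Delta$ and uniform initial position. Starting from $\pi$, the process $L^{-1}\bar x(L^2\cdot)$ converges in law to $\mathsf W$ as $L\to\infty$, uniformly on compact time intervals.
\end{proposition}

\begin{mainthm}\label{th2}
Fix $k\ge1$ and $T>0$. In the limit \eqref{eq.regime}, the law of $(\Xi_1,\dots,\Xi_k)$ under $\Pb_k$ converges in $C([0,T];\R^d/\Z^d)^k$ to that of $k$ independent copies of $\mathsf W$.
\end{mainthm}

\begin{proof}
By stationarity, for every $r>0$,
\[
\Pb_k\Big(\max_{j\le TL^2+1}\int_j^{j+1}|v_i(t)|\,dt\ge rL\Big)\le C(TL^2+2)(rL)^{-4}\to0.
\]
We may therefore round all times to integers. Theorem \ref{th1} with $s=1$ and Proposition \ref{prop.clt} then give convergence of the finite dimensional distributions.

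For tightness, let $0<r<1/10$. Take Lipschitz functions $\chi_0,\chi:\R^d/\Z^d\to[0,1]$, with $\chi_0\not\equiv0$ supported in $\{|x|\le r\}$, and with $\chi=1$ on $\{|x|\le2r\}$ and $\chi=0$ on $\{|x|\ge3r\}$. For both the particle and the jump process, the initial position is uniform and independent of the increments, by translation invariance. Applying \eqref{eq.main} to $\chi_0(x_i(0)/L)\prod_{j=1}^n\chi(x_i(j)/L)$ with $n=\lceil t_0L^2\rceil$ gives
\[
\Pb_k\Big(\max_{j\le n}|x_i(j)-x_i(0)|\ge4rL\Big)\le\bar\Pb\Big(\max_{j\le n}|\bar x(j)-\bar x(0)|\ge rL\Big)+\frac{n\eps^\theta}{\int\chi_0}.
\]
The upper limit of the right side is at most the probability that $\mathsf W$ moves by $r$ before time $t_0$, which is $o(t_0)$ as $t_0\to0$. By stationarity, summing over $O(T/t_0)$ intervals controls the modulus of continuity of $\Xi_i$.
\end{proof}

\subsubsection{Main result 3: Fick's law}
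\begin{mainthm}\label{th3}
For $y\in B$, let $\Xi_y$ be the rescaled trajectory of the particle starting at $y$. In the limit \eqref{eq.regime}, for every bounded continuous $\Psi$ on $C([0,T];\R^d/\Z^d)$,
\begin{equation}\label{eq.lln}
\frac1{\bar N}\sum_{y\in B}\Psi(\Xi_y)\longrightarrow E\,\Psi(\mathsf W)\qquad\text{in }L^2(\Pb).
\end{equation}
In particular, let $\rho_0:\R^d/\Z^d\to[0,1]$ be continuous, and colour each particle independently with probability $\rho_0(\Xi_y(0))$. Then for each $t\ge0$ the measure $\bar N^{-1}\sum_{y\text{ coloured}}\delta_{\Xi_y(t)}$ converges weakly, in probability, to $\rho(t,x)\,dx$, where
\[
\partial_t\rho=\kappa\Delta\rho,\qquad\rho(0)=\rho_0.
\]
\end{mainthm}

\begin{proof}
By \eqref{eq.gnz}, the first two moments of the left side of \eqref{eq.lln} are $\E_1\Psi(\Xi_1)+O(\eps)$ and $\E_2[\Psi(\Xi_1)\Psi(\Xi_2)]+O(\eps+\bar N^{-1})$. Theorem \ref{th2} gives \eqref{eq.lln}. For the last assertion take $\Psi(\Xi)=\rho_0(\Xi(0))\psi(\Xi(t))$ with $\psi$ continuous. The random colouring adds a variance $O(\bar N^{-1})$.
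\end{proof}

\subsection{Ideas of the proof}
To prove Theorem \ref{th1}, we show that the next move of a tagged particle has the law predicted by the jump process, whatever happened in a polynomially long past. Only the last $c|\log\eps|$ units of time are analysed collision by collision.

\subsubsection{Layers and long bonds}
Our recursion resembles the strategy of \cite{DHM24,DHM25}. There, time is cut into short layers, only correlations are carried from one layer to the next, and each cycle of collisions or overlaps pays a power of $\eps$. On the torus, \cite{DHM25} obtains this payment from \emph{long bonds}, that is, from contacts that are well separated in time. It also uses that a repeated contact through a periodic image forces a relative velocity almost parallel to a lattice vector. Lemma \ref{lem.bond} below is an elementary form of these two mechanisms. No theorem of those papers is used.

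We consider the disturbance caused by adding a particle to the gas, and estimate the probability that two such disturbances meet. After one layer the surrounding gas is again in equilibrium, while one added particle may have been replaced by three. A union bound returns us to pairs. The resulting inequality is linear and closes on two marked particles, so it loses only a factor $e^{Ct}$. The use of the invariant measure for long time control goes back to \cite{BLLS80,BGS16}.

\subsubsection{Amplifying a small kick}
Change the velocity of the tagged particle by $\eps^K$, where $K$ is large. A typical collision multiplies the change by a negative power of $\eps$. After $O(K)$ collisions, two copies of the particle with different kicks meet different partners and move independently. The average over the kick therefore has the Boltzmann statistics, for most configurations of the rest of the gas. Computing a variance through two copies in one environment is a familiar device; for the Lorentz gas see \cite{BBS83}.

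\subsubsection{Removing the kick}
The true dynamics has no kick. We prove that the kicked orbit is close, throughout a polynomially long past and future, to a true orbit whose law is almost the Gibbs measure. The true orbit is chosen to have the same initial and final \emph{positions}. The initial value problem is exponentially unstable, but this boundary value problem is stable with polynomial constants, because the walls of the hard sphere billiard are convex. The same convexity underlies the collision bound of \cite{BFK98}, which produces the long bonds in \cite{DHM25}.

Shadowing is a classical tool of hyperbolic dynamics \cite{Bow75}, and the monotone quadratic form that we use is standard for semi-dispersing billiards \cite{SC87}. The additional point here is to control the law of the shadowing orbit, polynomially in the time and in the number of particles. Since $K$ may be as large as we like, crude bounds are enough.

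\subsection{Plan of the paper}
Section \ref{sec.concepts} describes one time layer and the disturbance caused by an added particle. Section \ref{sec.int} contains the collision integrals and states the three main propositions. The first two are proved in Section \ref{sec.layers}, and the third in Section \ref{sec.shadow}. Section \ref{sec.final} proves Theorem \ref{th1}.

\section{Layers and disturbances}\label{sec.concepts}

Throughout, $\eps$ is sufficiently small, and $C,c>0$ depend only on $d$ unless stated otherwise. We set
\begin{equation}\label{eq.param}
\ell=|\log\eps|,\qquad\sigma=\eps^{3/4},\qquad\lambda=\eps^{1/8},\qquad b=\frac1{4d},
\end{equation}
and choose $h\in[\frac12\eps^{1/2},\eps^{1/2}]$ with $s/h$ an integer. A \textbf{layer} is a time interval of length $h$. The \textbf{free path} of $z=(x,v)$ is $t\mapsto x+tv$, and $z^+=(x+hv,v)$. We abbreviate $B\cup\{z\}$ to $B\cup z$.

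The exceptional set in Proposition \ref{prop.alex} can be taken invariant under translations and under adding a common velocity to all particles. So for \emph{every} fixed $z$, the evolution of $B\cup z$ is almost surely well defined when $B\cup z$ is admissible. For the same reason, almost surely no collision occurs at a prescribed time. We ignore these null sets.

\subsection{One layer}
\begin{definition}[Partners]\label{def.partner}
For $z=(x,v)$ with $|v|\le\ell$, the set of \textbf{partners} of $z$ is
\[
\Tc(z)=\big\{y=(x+tv+\eps\omega-tw,\,w):\ 0<t\le h,\ \omega\in\mathbb S^{d-1},\ |w|\le\ell,\ (v-w)\cdot\omega>0\big\}.
\]
If $|v|>\ell$ we put $\Tc(z)=\varnothing$. For $y\in\Tc(z)$, the isolated pair $\{z,y\}$ collides exactly once in $[0,h]$, at time $t$. We write $z^y$ and $y^z$ for the states of $z$ and $y$ at time $h$. The \textbf{three lines} of this collision are the free path of $y$ and the two outgoing straight paths, extended to all times. For $y\notin\Tc(z)$ we put $z^y=z^+$ and $y^z=y^+$.
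\end{definition}

Since $h\ell\ll1\le L$, the parameters $(t,\omega,w)$ are coordinates on $\Tc(z)$, and
\begin{equation}\label{eq.coord}
m(dy)=dt\,\beta_v(d\omega\,dw),\qquad\beta_v(d\omega\,dw)=\one_{|w|\le\ell}\,M(w)((v-w)\cdot\omega)_+\,d\omega\,dw.
\end{equation}
For $|v|\le\ell$ we thus have $m(\Tc(z))=h\nu(v)+O(\eps)$, and $ch\le m(\Tc(z))\le Ch\ell$.

\begin{lemma}\label{lem.flux}
Let $H_z$ be the event that some particle of $\Phi_tB$ is within distance $\eps$ of $x+tv$ for some $t\in[0,h]$. Then $\Pb(H_z)\le h\nu(v)+C\eps$ for every $z=(x,v)$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, radial and nonincreasing, equal to $1$ on $\{|x|\le\eps\}$ and to $0$ on $\{|x|\ge(1+r)\eps\}$, with $0<r<1$. Summing over the particles $(x_p(t),v_p(t))$ of $\Phi_tB$, we have
\[
\one_{H_z}\le\sum_p\chi(x_p(0)-x)+\int_0^h\sum_p\big(\nabla\chi(x_p(t)-x-tv)\cdot(v_p(t)-v)\big)_+\,dt.
\]
At each time the intensity of $\Phi_tB$ is at most $m$. In polar coordinates, the expectation is therefore at most $C\eps+(1+r)^{d-1}h\nu(v)$. Let $r\to0$.
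\end{proof}

The next lemma is a Poisson approximation in the spirit of the Chen--Stein method.

\begin{lemma}\label{lem.layer}
Let $z,z'$ have speeds at most $\ell$, and let $H=H_z\cup H_{z'}$ and $\Tc=\Tc(z)\cup\Tc(z')$. If $|\Psi|\le1$ and $\Psi$ vanishes on non-admissible configurations, then
\[
\E[\Psi(B)\one_H]=\int_\Tc\E\,\Psi(B\cup y)\,m(dy)+O(h^2\ell^2).
\]
\end{lemma}

\begin{proof}
Recall that $\eps\le4h^2$. Let $n_z=\#(B\cap\Tc(z))$. By \eqref{eq.gnz}, $\E n_z\ge h\nu(v)-C\eps$ and $\E n_z(n_z-1)\le Ch^2\ell^2$. Hence $\Pb(n_z\ge1)\ge h\nu(v)-Ch^2\ell^2$.

If $n_z\ge1$ and $H_z$ fails, some $y\in B\cap\Tc(z)$ has a collision during $[0,h]$. Considering its first collision, we see that $B\setminus\{y\}\in H_y$. By \eqref{eq.gnz} and Lemma \ref{lem.flux}, this has probability at most $Ch^2\ell^2$. Together with the upper bound on $\Pb(H_z)$, this shows that $H_z$ and $\{n_z\ge1\}$ differ by an event of probability $O(h^2\ell^2)$.

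The same holds for $z'$. The second factorial moment of $\#(B\cap\Tc)$ is $O(h^2\ell^2)$, so $\E|\one_H-\#(B\cap\Tc)|\le Ch^2\ell^2$. Now apply \eqref{eq.gnz} once more.
\end{proof}

Given $z,z'$ and $y\in\Tc$ as in this lemma, we call $B$ \textbf{clear} if, during $[0,h]$, no particle of $\Phi_tB$ comes within $\eps$ of the free paths of $z,z',y$, or of the lines of the collisions of $y$ with $z$ and with $z'$. By Lemma \ref{lem.flux}, $B$ is clear with probability $1-O(h\ell)$. When it is clear, it does not interact during the layer with any of the systems $\{y\}$, $\{z,y\}$, $\{z',y\}$.

\subsection{Disturbances}
\begin{definition}
Suppose $B\cup z$ is admissible. A particle of $B$ is \textbf{affected} by $z$ from the infimum of the times at which its positions in the evolutions of $B$ and of $B\cup z$ differ. The added particle counts as affected from time $0$. The \textbf{disturbance} $D_t(z;B)\subset\T$ consists of the position of the added particle at time $t$, together with \emph{both} positions at time $t$ of each particle of $B$ affected by then.

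We say that $z$ and $z'$ are \textbf{linked} in $B$ up to time $T$ if $B\cup z$ or $B\cup z'$ is not admissible, or if
\[
\operatorname{dist}\big(D_t(z;B),D_t(z';B)\big)\le2\eps\quad\text{for some }t\in[0,T].
\]
The $\Pb$-probability of this event is denoted by $P_T(z,z')$.
\end{definition}

\begin{lemma}[Superposition]\label{lem.super}
Suppose no two of $z_1,\dots,z_k$ are linked in $B$ up to time $T$. Then no particle is affected by two of them by time $T$. In the evolution of $B\cup\{z_1,\dots,z_k\}$ on $[0,T]$, a particle affected by $z_i$ by time $T$ moves as in $B\cup z_i$, and all the remaining particles move as in $B$.
\end{lemma}

\begin{proof}
A particle affected by two additions would contribute its position in $\Phi_TB$ to both disturbances. So the description defines a candidate motion, and we check that it obeys the hard sphere rules.

Fix a time $t$ and a particle $p$. At most one of the sets $D_t(z_i;B)$ comes within $\eps$ of the candidate position of $p$. After relabelling, none with $i\ge2$ does. Consider the particles affected by time $t$ by some $z_i$ with $i\ge2$. They are farther than $\eps$ from $p$ in the candidate motion. In the evolution of $B\cup z_1$ they are either absent or at their positions in $\Phi_tB$, which are also farther than $\eps$ from $p$. Every other particle, including $p$, has the same path near time $t$ in the candidate motion and in the evolution of $B\cup z_1$. Hence $p$ obeys the hard sphere rules near time $t$.
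\end{proof}

\section{The collision integrals}\label{sec.int}

\subsection{Long bonds}
\begin{lemma}\label{lem.vel}
Let $|v|\le\ell$, and let $U\subset\R^d$ have Lebesgue measure $|U|\le1$. For each $q\in\{w,v^*,w^*,v^*-w^*\}$,
\[
\beta_v(q\in U)\le C\ell\,|U|^{1/d}.
\]
\end{lemma}

\begin{proof}
Bound $((v-w)\cdot\omega)_+$ by $2\ell$. For fixed $\omega$, both $w$ and $v^*-w^*$ are isometric images of $w$, which gives $C\ell|U|$.

Next, $v^*-v=r\omega$, where $r=(w-v)\cdot\omega$ has a bounded density for fixed $\omega$. Polar coordinates give the bound $C\ell\int_{U-v}|\xi|^{1-d}d\xi\le C\ell|U|^{1/d}$.

Finally, $w^*-v$ is the projection of $w-v$ on $\omega^\perp$, and has a bounded density on that hyperplane. Since $\int d\omega\int_{\omega^\perp}F=C\int_{\R^d}F(\xi)|\xi|^{-1}d\xi$, we get $C\ell|U|^{1-1/d}\le C\ell|U|^{1/d}$.
\end{proof}

\begin{lemma}\label{lem.bond}
Let $a\in\T$.
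\begin{enumerate}
\item Let $U(a)$ be the set of $u\in\R^d$ with $|u|\le3\ell$ such that either $|u|<\lambda$, or $|a+tu|\le3\eps$ for some $t$ with $\sigma\le|t|\le2\ell$. Then $|U(a)|\le\ell^C\eps^{1/4}$.
\item If $0<|u|\le2\ell$ and $r\le1$, then $|\{t\in[0,\ell]:|a+tu|\le r\}|\le\ell^Cr/|u|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both statements only lifts $\tilde a\in\R^d$ of $a$ with $|\tilde a|\le7\ell^2$ matter, and there are at most $\ell^C$ of them. In (1), the inequality $|\tilde a+tu|\le3\eps$ puts $u$ within $3\eps/\sigma=3\eps^{1/4}$ of $\R\tilde a$. The ball $|u|<\lambda$ has measure at most $C\eps^{1/4}$. In (2), each lift contributes an interval of length at most $2r/|u|$.
\end{proof}

For two states $z,z'$, write $a(t)=x+tv-x'-tv'$. We call the pair \textbf{safe} if $|v-v'|\ge\lambda$ and $|a(t)|>2\eps$ for all $t\in[0,\ell]$.

\begin{lemma}\label{lem.safe}
Let $z,z'$ have speeds at most $\ell$; they may coincide. Outside a subset of $\Tc(z)$ of measure at most $h\ell^C\eps^b$, every partner $y$, with coordinates $(t,\omega,w)$, has the following properties.
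\begin{enumerate}
\item The four pairs
\begin{equation}\label{eq.four}
(z^y,y^z),\qquad(z^y,z'^+),\qquad(y^z,z'^+),\qquad(y^+,z'^+)
\end{equation}
are safe.
\item If $|a(t)|>4\ell\sigma$, the three lines of the collision stay farther than $2\eps$ from the free path of $z'$ during $[0,h]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the partners with $t>h-\sigma$, which have measure at most $C\ell\sigma\le Ch\ell\eps^{1/4}$. Also discard those for which $v^*-w^*\in U(0)$, or $q-v'\in U(a(t))$ for some $q\in\{w,v^*,w^*\}$. By Lemmas \ref{lem.vel} and \ref{lem.bond}(1), applied for each $t$, they have measure at most $h\ell^C\eps^b$.

At time $t$ each of the three lines is within $\eps$ of $x+tv$. So for a remaining partner, and for $\sigma\le|t'-t|\le2\ell$, each line is farther than $2\eps$ from $x'+t'v'$ at time $t'$, and the two outgoing lines are farther than $2\eps$ from each other. The relative velocities in \eqref{eq.four} are at least $\lambda$. This proves (1), because $[h,h+\ell]$ lies in this range of $t'$.

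For (2) it remains to consider $|t'-t|<\sigma$. The distance is then at least $|a(t)|-3\ell\sigma-\eps>2\eps$.
\end{proof}

\subsection{Weights and dispersion}
Fast particles collide often. We compensate with the weight
\[
W(v,v')=e^{\gamma(2|v|^2+|v'|^2)}+e^{\gamma(|v|^2+2|v'|^2)},\qquad\gamma=b/500.
\]
The next estimate is a variant of Grad's bound for the gain operator.

\begin{lemma}\label{lem.weight}
For all $v,v'$,
\[
\int\big[W(v^*,w^*)+W(v^*,v')+W(w^*,v')+W(w,v')\big]\,d\beta_v\le CW(v,v').
\]
\end{lemma}

\begin{proof}
Let $v_\perp=v-(v\cdot\omega)\omega$ and $\gamma'\in\{\gamma,2\gamma\}$. By \eqref{eq.coll},
\[
|v^*|^2\le|v|^2+|w|^2-(v\cdot\omega)^2,\qquad|w^*|^2\le|v|^2+|w|^2-|v_\perp|^2.
\]
Moreover $\int(e^{-\gamma'(v\cdot\omega)^2}+e^{-\gamma'|v_\perp|^2})\,d\omega\le C/(1+|v|)$. Since $3\gamma<1/2$ and $1+|v|\le Ce^{\gamma'|v|^2}$, it follows that
\begin{equation}\label{eq.grad}
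\int e^{\gamma|w|^2}\big(e^{\gamma'|v^*|^2}+e^{\gamma'|w^*|^2}+e^{\gamma'|w|^2}\big)\,d\beta_v\le Ce^{\gamma'|v|^2}.
\end{equation}
This bounds the last three terms. For the first, conservation of energy gives
\[
W(v^*,w^*)=e^{\gamma|v|^2}e^{\gamma|w|^2}\big(e^{\gamma|v^*|^2}+e^{\gamma|w^*|^2}\big),
\]
whose integral is at most $Ce^{2\gamma|v|^2}$ by \eqref{eq.grad}.
\end{proof}

Let $\rho=|v-v'|$. For $y\in\Tc(z)\cup\Tc(z')$, let $\rho^y$ be the distance between the velocities of $z^y$ and $z'^y$. We call $y$ \textbf{common} if it belongs to both sets. We call $y$ \textbf{dispersing} if either
\begin{enumerate}
\item[(a)] $y$ is not common and $\rho^y\ge\lambda$, or
\item[(b)] $y$ is common, $\rho<\lambda$ and $\rho^y\ge\eps^{-1/4}\rho$.
\end{enumerate}

\begin{lemma}\label{lem.disp}
Let $z,z'$ have speeds at most $\ell$, with $\rho>0$, and let $\vartheta=\eps^{1/6}$. The non-dispersing partners have measure at most
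\[
h\ell^C\eps^{1/8}+C\ell\,\big|\{t\in[0,h]:|a(t)|\le\vartheta\rho\}\big|.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem.vel}, the non-common partners with $\rho^y<\lambda$ have measure at most $Ch\ell\lambda$.

Let $y$ be common, with coordinates $(t,\omega,w)$ in $\Tc(z)$ and $(t',\omega',w)$ in $\Tc(z')$. Comparing the two expressions for its position gives, in $\R^d$,
\begin{equation}\label{eq.two}
a(t)+(t'-t)(w-v')=\eps(\omega'-\omega).
\end{equation}
Discard $y$ if $|a(t)|\le\vartheta\rho$, or if $r:=(v-w)\cdot\omega<\vartheta$, or if the sine of the angle between $a(t)$ and $w-v'$ is less than $\vartheta$. By \eqref{eq.coord}, the discarded set satisfies the stated bound.

For the remaining $y$, project \eqref{eq.two} orthogonally to $w-v'$ to get $\eps|\omega-\omega'|\ge\vartheta^2\rho$. In particular $\rho\le2\eps^{2/3}<\lambda$. The two velocity changes are $-r\omega$ and $-r'\omega'$, with $r'>0$. Therefore
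\[
\eps^{-1}\vartheta^3\rho\le r|\omega-\omega'|\le2|r\omega-r'\omega'|\le2(\rho+\rho^y).
\]
Since $\eps^{-1}\vartheta^3=\eps^{-1/2}$, this gives (b).
\end{proof}

\subsection{The main propositions}
\begin{proposition}[Disturbances rarely meet]\label{prop.link}
There is $c_1=c_1(d)\in(0,1/2)$ such that $P_T(z,z')\le\eps^{b/3}$ for all $T\le c_1\ell$ and all safe pairs with speeds at most $6\sqrt\ell$.
\end{proposition}

Fix a multiple $\tau$ of $s$ with $c_1\ell/2\le\tau\le c_1\ell-1$. For complex measurable functions $f,g$ bounded by $1$, consider the path functional
\begin{equation}\label{eq.G}
G=f\big(z(s),z(2s),\dots,z(\tau)\big)\,\Big[g(z(\tau+s))-\bar\E_{z(\tau)}g(\bar z(s))\Big].
\end{equation}
Let $G(z;B)$ be its value on the path of the particle $z$ added to $B$, and set it to $0$ if $B\cup z$ is not admissible. For $u\in\R^d$ write $z+u=(x,v+u)$.

\begin{proposition}[Two copies decorrelate]\label{prop.two}
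There is $c_2=c_2(d)>0$ such that the following holds for every integer $K\ge1$ and all $\eps$ small enough depending on $(d,K)$. If $|u|,|u'|\le\eps$ and $|u-u'|\ge\eps^K$, then
\[
\Big|\int\E\big[G(z+u;B)\,\overline{G(z+u';B)}\big]\,\pi(dz)\Big|\le\eps^{c_2}.
\]
\end{proposition}

For the last proposition, list the particles of $B$ in a uniformly random order after the tagged ones. A configuration with $N$ particles in all is then a point $Z=(X,V)\in\T^N\times\R^{dN}$, and we use the Euclidean distance. On the admissible set, $\Pb_k$ has density $c_Ne^{-|V|^2/2}$.

\begin{proposition}[A small kick can be removed]\label{prop.kick}
There is an integer $K_0=K_0(d)$ with the following property. Let $\Lambda\ge\eps^{-1}+\bar N$, let $1\le n_0\le n_1\le\Lambda$ be integers, and let $|u|\le\Lambda^{-K_0}$. Denote by $Z^u(t)$ the evolution of $Z$ in which $u$ is added to the velocity of the first particle at time $n_0s$. If $\eps$ is small enough depending on $(d,k)$, there is a measurable map $\Theta$, preserving the number of particles, such that for $Z$ of law $\Pb_k$:
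\begin{enumerate}
\item the law of $\Theta(Z)$ is within $C_k/\Lambda$ of $\Pb_k$ in total variation;
\item with probability at least $1-C_k/\Lambda$, we have $|\Phi_{js}\Theta(Z)-Z^u(js)|\le1/\Lambda$ for all $0\le j\le n_1$.
\end{enumerate}
\end{proposition}

\section{Proof of Propositions \ref{prop.link} and \ref{prop.two}}\label{sec.layers}

\subsection{The recursion for two disturbances}
\begin{proof}[Proof of Proposition \ref{prop.link}]
For integers $n\ge0$ with $nh\le\ell$, let
\[
p_n=\sup_{(z,z')\text{ safe}}\frac{P_{nh}(z,z')}{W(v,v')}.
\]
Pairs in which a speed exceeds $\ell$ contribute at most $e^{-\gamma\ell^2}\le\eps$ to this supremum.

\emph{Step 1: one layer.} Let $z,z'$ have speeds at most $\ell$, and suppose that $|a(t)|>2\eps$ on $[0,h]$. Let $F(B)$ be the indicator that they are linked in $B$ up to time $(q+1)h$. We use the notation of Lemma \ref{lem.layer}.

On $H^c$ both particles fly freely during the layer and affect nothing. They are then linked exactly when $z^+$ and $z'^+$ are linked in $\Phi_hB$ up to time $qh$. Since $\Phi_hB$ has law $\Pb$,
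\begin{equation}\label{eq.step}
P_{(q+1)h}(z,z')\le P_{qh}(z^+,z'^+)+\int_{\Tc(z)\cup\Tc(z')}\E F(B\cup y)\,m(dy)+Ch^2\ell^2.
\end{equation}

By symmetry it suffices to treat $y\in\Tc(z)$. Suppose that $y$ is not exceptional in Lemma \ref{lem.safe}, that $|a(t)|>4\ell\sigma$ at its collision time, and that $B$ is clear. During the layer, $D_t(z';B\cup y)$ is the free path of $z'$, while $D_t(z;B\cup y)$ lies on the free path of $z$ and the three lines. So no link is formed during the layer. With $B'=\Phi_hB$, the three systems $B\cup y$, $B\cup\{y,z\}$ and $B\cup\{y,z'\}$ have become
\[
B'\cup y^+,\qquad B'\cup\{z^y,y^z\},\qquad B'\cup\{y^+,z'^+\}.
\]
Suppose that none of the four pairs \eqref{eq.four} is linked in $B'$ up to time $qh$. Lemma \ref{lem.super}, applied to $(y^+,z'^+)$ and to $(z^y,y^z)$, gives for $0\le t\le qh$
\begin{align*}
D_{h+t}(z';B\cup y)&=D_t(z'^+;B'),\\
D_{h+t}(z;B\cup y)&\subset D_t(z^y;B')\cup D_t(y^z;B')\cup D_t(y^+;B').
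\end{align*}
For the inclusion, note that a particle whose paths in $B'\cup y^+$ and $B'\cup\{z^y,y^z\}$ have differed must be affected by one of the three additions. Each of its two positions is either its position in $\Phi_tB'$ or its position after one of these additions, and so belongs to the right side. By our assumption on the last three pairs, the two disturbances are farther than $2\eps$ apart, and $F(B\cup y)=0$.

The four pairs are safe and $B'$ has law $\Pb$. Hence
\[
\E F(B\cup y)\le Ch\ell+p_q\big[W(v^*,w^*)+W(v^*,v')+W(w^*,v')+W(w,v')\big].
\]
Bound $F$ by $1$ for the other partners. Lemmas \ref{lem.safe} and \ref{lem.weight} turn \eqref{eq.step} into
\begin{equation}\label{eq.rec}
P_{(q+1)h}(z,z')\le P_{qh}(z^+,z'^+)+Chp_qW(v,v')+h\ell^C\eps^b+C\ell\,\big|\{t\in[0,h]:|a(t)|\le4\ell\sigma\}\big|.
\end{equation}

\emph{Step 2: iteration.} Start from a safe pair with speeds at most $\ell$, and iterate \eqref{eq.rec} along its free motion for $n$ layers. The hypothesis of Step 1 holds in each of them. The final term, a value of $P_0$, is $O(\eps)$. By Lemma \ref{lem.bond}(2), the last terms in \eqref{eq.rec} add up to at most $\ell^C\sigma/\lambda\le\eps^b$. Since $W\ge1$,
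\[
p_n\le\ell^C\eps^b+Ch\sum_{q<n}p_q,\qquad\text{and hence}\qquad p_n\le\ell^C\eps^be^{Cnh}.
\]
Choose $c_1$ so that $e^{Cnh}\le\eps^{-b/4}$ for $nh\le c_1\ell+h$. For speeds at most $6\sqrt\ell$ we have $W\le2\eps^{-108\gamma}\le2\eps^{-b/4}$. As $P_T$ is nondecreasing in $T$, we conclude that $P_T\le\ell^C\eps^{b/2}\le\eps^{b/3}$.
\end{proof}

\subsection{The comparison for two copies}
\begin{proof}[Proof of Proposition \ref{prop.two}]
Let $n=(\tau+s)/h$. We regard $G$ as a function of the states at times $0,h,\dots,nh$. Note that $|G|\le2$.

\emph{Step 1: a Markov chain of pairs.} Define $(Z_j,Z_j')_{0\le j\le n}$ as follows. It starts from $(z+u,z+u')$, where $z$ has law $\pi$. From a pair $(z,z')$, with $\Tc=\Tc(z)\cup\Tc(z')$, it moves to $(z^+,z'^+)$ with probability $1-m(\Tc)$. Otherwise it \textbf{draws} a partner $y$ from the normalized restriction of $m$ to $\Tc$, and moves to $(z^y,z'^y)$. We write $\mathbf P$ and $\mathbf E$ for the law and expectation of this chain.

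Each coordinate is itself a Markov chain, with a kernel $\Kc$. By \eqref{eq.coord}, from a state with speed at most $\ell$, this kernel is within $Ch^2\ell^2$ in total variation of the time $h$ kernel of the linear Boltzmann process. Indeed, the paths with at most one jump agree up to an error of this size, and two jumps have probability $O(h^2\ell^2)$.

The laws of $Z_0$ and $Z_0'$ are within $C\eps$ of $\pi$, and $\pi(|v|>4\sqrt\ell)\le C\eps^4$. So each coordinate can be coupled to agree with the sampled stationary jump process, except with probability $h\ell^C$. If $j_*$ is the first index at which one of the two speeds exceeds $4\sqrt\ell$, it follows that
\begin{equation}\label{eq.speed}
\mathbf P(j_*\le n)\le h\ell^C.
\end{equation}

\emph{Step 2: replacing the gas by the chain.} For a history $\mathbf z=(z_0,\dots,z_j)$, let $G_{\mathbf z}(B)$ be the value of $G$ on the sequence that begins with $\mathbf z$ and continues with the sampled path of the particle $z_j$ added to $B$. It is $0$ if $B\cup z_j$ is not admissible. Put
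\[
Q_j(\mathbf z,\mathbf z')=\E\big[G_{\mathbf z}(B)\overline{G_{\mathbf z'}(B)}\big].
\]
The quantity to be estimated is $\mathbf EQ_0$, and $Q_n(\mathbf z,\mathbf z')=G(\mathbf z)\overline{G(\mathbf z')}+O(\eps)$. Suppose that $j<n$ and that the last states $z,z'$ of the two histories have speeds at most $4\sqrt\ell$. Writing $\mathbf zz^+$ for concatenation, we claim that
\begin{equation}\label{eq.Q}
Q_j(\mathbf z,\mathbf z')=(1-m(\Tc))\,Q_{j+1}(\mathbf zz^+,\mathbf z'z'^+)+\int_\Tc Q_{j+1}(\mathbf zz^y,\mathbf z'z'^y)\,m(dy)+O(h\ell^C\eps^{b/3}).
\end{equation}

To see this, set
\[
\Psi(B)=G_{\mathbf z}(B)\overline{G_{\mathbf z'}(B)},\qquad\widetilde\Psi(B)=G_{\mathbf zz^+}(\Phi_hB)\overline{G_{\mathbf z'z'^+}(\Phi_hB)}.
\]
These functions agree on $H^c$, and $\E\widetilde\Psi=Q_{j+1}(\mathbf zz^+,\mathbf z'z'^+)$ by invariance. Lemma \ref{lem.layer} gives
\begin{equation}\label{eq.diff}
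\E\Psi=\E\widetilde\Psi+\int_\Tc\E\big[\Psi(B\cup y)-\widetilde\Psi(B\cup y)\big]\,m(dy)+O(h^2\ell^2).
\end{equation}
Discard the partners that have speed above $4\sqrt\ell$ or are initially within $\eps$ of $z$ or $z'$. Also discard those for which one of
\[
(z^y,y^z),\qquad(z'^y,y^{z'}),\qquad(z^+,y^+),\qquad(z'^+,y^+)
\]
is unsafe. Apply Lemma \ref{lem.safe}(1) to $(z,z)$, $(z,z')$, $(z',z)$ and $(z',z')$. It shows that the discarded set has measure at most $h\ell^C\eps^b$.

For a remaining partner, all speeds in these four pairs are at most $6\sqrt\ell$. By Proposition \ref{prop.link}, with probability $1-O(h\ell+\eps^{b/3})$ the configuration $B$ is clear and none of the pairs is linked in $\Phi_hB$ up to time $c_1\ell$. On this event, Lemma \ref{lem.super} lets us delete the partner at time $h$ from each of the four systems, without changing the later path of the other added particle. Thus
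\begin{align*}
\E\Psi(B\cup y)&=Q_{j+1}(\mathbf zz^y,\mathbf z'z'^y)+O(\eps^{b/3}),\\
\E\widetilde\Psi(B\cup y)&=Q_{j+1}(\mathbf zz^+,\mathbf z'z'^+)+O(\eps^{b/3}).
\end{align*}
Inserting this in \eqref{eq.diff} proves \eqref{eq.Q}.

The main terms in \eqref{eq.Q} are exactly one step of the chain. Summing up to the index $\min(n,j_*)$ and using \eqref{eq.speed}, we obtain
\begin{equation}\label{eq.chain}
\big|\mathbf EQ_0-\mathbf E\big[G(Z)\overline{G(Z')}\big]\big|\le\ell^C\eps^{b/3}.
\end{equation}

\emph{Step 3: the two copies separate.} Let $\mathcal N$ be the total number of draws. It is dominated by a binomial variable with parameters $n$ and $Ch\ell$, so $\mathbf E\mathcal N^2\le\ell^C$. Stop the chain at $j_*$ or at the first non-dispersing draw, whichever comes first. Until then the distance $\rho_j$ between the two velocities is positive.

We sum the bound of Lemma \ref{lem.disp} over the steps up to the stop. Group these steps into at most $\mathcal N+1$ runs, each ending with a draw or with the last step. Within a run, $\rho_j$ is constant and the functions $a(t)$ are successive pieces of one free relative motion. By Lemma \ref{lem.bond}(2), the times at which $|a(t)|\le\vartheta\rho_j$ have measure at most $\ell^C\vartheta$ in each run. Hence the probability of stopping because of a non-dispersing draw is at most $\ell^C\eps^{1/8}$.

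Before the stop, each step has a draw with conditional probability at least $ch$. So the probability of having no stop and fewer than $4K$ draws by time $\tau$ is at most
\[
2^{4K}(1-ch/2)^{\tau/h}\le2^{4K}\eps^{cc_1/4}.
\]
A dispersing draw replaces $\rho$ by at least $\min(\lambda,\eps^{-1/4}\rho)$. Since $\rho_0\ge\eps^K$, after $4K$ such draws we have $\rho\ge\lambda$. From then on, dispersing draws are not common and preserve the bound $\rho\ge\lambda$.

Let $\mathcal N'$ be the number of common draws between times $\tau$ and $\tau+s$. We have shown that $\mathbf P(\mathcal N'\ne0)\le\eps^{c_3}$ for small $\eps$, where $c_3>0$ depends only on $d$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.common}
\mathbf E\mathcal N'\le\ell^C\eps^{c_3/2}.
\end{equation}

\emph{Step 4: conclusion.} From a pair $(z,z')$, the kernel of the chain differs from $\Kc\otimes\Kc$ in total variation by at most $Cm(\Tc(z)\cap\Tc(z'))+Ch^2\ell^2$. If we let the two coordinates evolve independently after time $\tau$, the expectation in \eqref{eq.chain} therefore changes by at most $C\,\mathbf E\mathcal N'+Ch\ell^2$.

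After this change, condition on the chain up to time $\tau$. The expectation is then at most $2\,\mathbf E|e(Z_{\tau/h})|$ in modulus, where
\[
e(z)=\Kc^{s/h}g(z)-\bar\E_zg(\bar z(s)).
\]
By Step 1, $|e(z)|$ is at most $Ch\ell^2$ plus twice the probability that the jump process started at $z$ has speed above $\ell$ at one of the times $jh\le s$. The law of $Z_{\tau/h}$ is within $h\ell^C$ of $\pi$, so $\mathbf E|e(Z_{\tau/h})|\le h\ell^C$. Together with \eqref{eq.chain} and \eqref{eq.common}, this proves the proposition with $c_2=\min(b,c_3)/4$.
\end{proof}

\section{Proof of Proposition \ref{prop.kick}}\label{sec.shadow}

In this section multiplicative constants may depend on $k$. The exponent in $\Lambda^C$ depends only on $d$. Choose $\delta\in[\frac12\Lambda^{-24},\Lambda^{-24}]$ with $s/\delta$ an integer.

\subsection{Tame configurations}
The \textbf{gap} of a pair of particles $p,q$ is $|x_p-x_q|-\eps$, and $\omega_{pq}$ is the direction of $x_p-x_q$.

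\begin{definition}
A configuration $Z=(X,V)$ is \textbf{tame} if
\begin{enumerate}
\item[(a)] $N\le\Lambda^2$ and $|V|\le\Lambda$;
\item[(b)] all gaps in $Z$ and in $\Phi_\delta Z$ are at least $\delta^{3/2}$;
\item[(c)] at most one pair has a gap at most $4\Lambda\delta$, and this pair satisfies $|(v_p-v_q)\cdot\omega_{pq}|\ge\delta^{1/4}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.tame}
(1) With $\Pb_k$-probability at least $1-C/\Lambda$, all the configurations $\Phi_{j\delta}Z$ with $0\le j\le\Lambda/\delta$ are tame.

(2) If $Z$ is tame, then $\Phi_\delta$ is smooth on the ball of radius $\delta^2$ around $Z$, with first and second derivatives bounded by $\Lambda^C$. An orbit starting in this ball has at most one collision in $[0,\delta]$, and none in $[0,\delta^2]$.
\end{lemma}

\begin{proof}
(1) Condition (a) is conserved by the flow. It fails with probability at most $C/\Lambda$, since $\E_k|V|^2=d\,\E_kN\le C\Lambda$.

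We have $\Pb_k\le2\,\pi^{\otimes k}\otimes\Pb$. By \eqref{eq.gnz}, for $r\le\eps$, the expected number of pairs with gap at most $r$ is at most $C\Lambda r$. The expected number of choices of two distinct such pairs is at most $C\Lambda^2r^2$. Given the positions, $(v_p-v_q)\cdot\omega_{pq}$ is a Gaussian variable of variance $2$. By invariance, (b) or (c) therefore fails at a given time with probability at most
\[
C\big(\Lambda\delta^{3/2}+\Lambda^4\delta^2+\Lambda^2\delta^{5/4}\big)\le C\Lambda^4\delta^{5/4}.
\]
Summing over $j$ gives $C\Lambda^5\delta^{1/4}\le C/\Lambda$.

(2) For orbits starting in the ball, all relative speeds are at most $2\Lambda$, by conservation of energy. So only the pair in (c) can collide during $[0,\delta]$. If there is no such pair, $\Phi_\delta$ is free flight.

Otherwise let $\mathsf g(t)$ be the gap of this pair under free flight. Since $\Lambda\delta\ll\eps$, we have $|\mathsf g''|\le C\Lambda^2/\eps\le C\Lambda^3$ on $[0,\delta]$. Moving the initial point within the ball changes $\mathsf g$ by $O(\delta^2)$ and $\mathsf g'(0)$ by $O(\Lambda^2\delta^2)$. Thus $\mathsf g'$ has a fixed sign, and $|\mathsf g'|\ge\delta^{1/4}/2$ on $[0,\delta]$, throughout the ball.

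If the orbit of $Z$ has no collision, then (b) shows that the same holds throughout the ball. If it has a collision, then by (b) the collision time is at least $\delta^{3/2}/(2\Lambda)$ away from $0$ and from $\delta$. This time moves by $O(\delta^{7/4})$ within the ball, which is much smaller. After the collision the pair separates for the rest of the step. The collision time is the unique zero of $\mathsf g$, so the implicit function theorem and \eqref{eq.coll} give the derivative bounds.
\end{proof}

\subsection{The boundary value problem}
For $J\le\Lambda/\delta$ and $\mathbf Z=(Z_0,\dots,Z_J)$, with $Z_j=(X_j,V_j)$, define
\[
\Fc(\mathbf Z)=\Big(X_0,\ \big(Z_{j+1}-\Phi_\delta Z_j\big)_{0\le j<J},\ X_J\Big).
\]
The source and the target have the same dimension $2dN(J+1)$, which is at most $\Lambda^C$ when $N\le\Lambda^2$. The usual norms on these spaces are then equivalent up to factors $\Lambda^C$. True orbits are the points at which the middle entries vanish.

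\begin{lemma}\label{lem.bvp}
If $Z_0,\dots,Z_{J-1}$ are tame, then $D\Fc(\mathbf Z)$ is invertible and $\|D\Fc(\mathbf Z)^{-1}\|\le\Lambda^C$.
\end{lemma}

\begin{proof}
We first recall how a tangent vector $(\xi,\zeta)$, with $\xi$ the variation of $X$ and $\zeta$ that of $V$, moves under the linearized flow. In free flight $\dot\xi=\zeta$ and $\dot\zeta=0$, so $\frac d{dt}(\xi\cdot\zeta)=|\zeta|^2$.

A collision of $p$ and $q$ is the reflection $R$ of $V$ in the wall $|x_p-x_q|=\eps$. The unit normal $\mathbf n$ has components $\omega_{pq}/\sqrt2$ and $-\omega_{pq}/\sqrt2$ in the slots $p$ and $q$, and $V\cdot\mathbf n<0$ before the collision. The variation of the collision point is
\[
\eta=\xi-\frac{\xi\cdot\mathbf n}{V\cdot\mathbf n}V.
\]
The corresponding variation $\mathbf n'$ of the normal is orthogonal to $\mathbf n$ and satisfies $\eta\cdot\mathbf n'=|\eta_p-\eta_q|^2/(\sqrt2\,\eps)\ge0$. Differentiating the reflection law gives
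\[
\xi^+=R\xi,\qquad\zeta^+=R\zeta-2(V\cdot\mathbf n')\mathbf n-2(V\cdot\mathbf n)\mathbf n'.
\]
Consequently
\begin{equation}\label{eq.mono}
|\xi^+|=|\xi|,\qquad\xi^+\cdot\zeta^+-\xi\cdot\zeta=2|V\cdot\mathbf n|\,\eta\cdot\mathbf n'\ge0.
\end{equation}

Now let $D\Fc(\mathbf Z)$ send $(\xi_j,\zeta_j)_{j\le J}$ to $(\xi_0,(e_j)_{j<J},\xi_J)$, and put
\[
E=|\xi_0|+|\xi_J|+\sum_j|e_j|,\qquad S=\max_j|(\xi_j,\zeta_j)|.
\]
During the $j$-th step, transport $(\xi_j,\zeta_j)$ along the orbit of $Z_j$. It ends at $(\xi_{j+1},\zeta_{j+1})-e_j$. Let $I$ be the integral of $|\zeta|^2$ over all the steps. Adding up the increments of $\xi\cdot\zeta$ and using \eqref{eq.mono}, we get
\[
I\le\xi_J\cdot\zeta_J-\xi_0\cdot\zeta_0+\sum_j\big(2S|e_j|+|e_j|^2\big)\le2SE+E^2.
\]

Collisions preserve $|\xi|$ and the total time is at most $\Lambda$, so $|\xi_j|\le E+(\Lambda I)^{1/2}$. Each step begins with a free flight of length at least $\delta^2$, so $\delta^2|\zeta_j|^2\le I$ for $j<J$. Finally, $|\zeta_J|\le\Lambda^C|(\xi_{J-1},\zeta_{J-1})|+E$ by Lemma \ref{lem.tame}(2). Altogether $S\le\Lambda^C(E+\sqrt{SE})$, and hence $S\le\Lambda^CE$. The square matrix $D\Fc(\mathbf Z)$ is thus injective, with the stated bound on its inverse.
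\end{proof}

\subsection{The shadowing map}
Let $J=n_1s/\delta$ and $Z_j=Z^u(j\delta)$, where at the time of the kick we take the state just after it. Then
\[
\Fc(\mathbf Z)=(X_0,\mathbf e,X_J),
\]
where $\mathbf e$ is a fixed vector of norm $|u|$ recording the kick. Let $\mathcal G$ be the set of initial configurations for which $Z_0,\dots,Z_{J-1}$ are tame. Just after the kick, the law of the configuration is within $C|u|$ of $\Pb_k$ in total variation. Applying Lemma \ref{lem.tame}(1) before and after the kick gives $\Pb_k(\mathcal G)\ge1-C/\Lambda$.

\emph{Construction.} Let $Z_0\in\mathcal G$. By Lemmas \ref{lem.tame}(2) and \ref{lem.bvp}, there is $C_1=C_1(d)$ such that
\[
\big\|D\Fc(\mathbf Z)^{-1}\big(D\Fc(\widetilde{\mathbf Z})-D\Fc(\mathbf Z)\big)\big\|\le1/2\qquad\text{whenever }|\widetilde{\mathbf Z}-\mathbf Z|\le r:=\Lambda^{-C_1}.
\]
On this ball, $\Fc$ is injective and $\|D\Fc^{-1}\|\le\Lambda^C$. By the contraction mapping theorem, its image contains a ball of radius $\Lambda^{-C}$ around $\Fc(\mathbf Z)$. If $K_0$ is large, there is therefore a unique $\mathbf Z'$ in the ball with
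\begin{equation}\label{eq.shadow}
\Fc(\mathbf Z')=(X_0,0,X_J),\qquad\text{and}\qquad|\mathbf Z'-\mathbf Z|\le\Lambda^C|u|\le\min(r/4,1/\Lambda).
\end{equation}
This $\mathbf Z'$ is a true orbit. Set $\Theta(Z_0)=Z_0'$, and let $\Theta$ be the identity outside $\mathcal G$. This proves part (2) of the proposition.

\emph{Injectivity on $\mathcal G$.} If two points of $\mathcal G$ have the same image, they have the same true orbit $\mathbf Z'$. Their kicked orbits are then within $r/2$ of each other, and have the same value $(X_0',\mathbf e,X_J')$ of $\Fc$. So they coincide.

\emph{The Jacobian.} Let $\Gamma^u$ be the map $(X_0,V_0)\mapsto(X_0,X_J)$ for the kicked dynamics, and let $\Gamma^0$ be the same map without the kick. The change of variables
\[
\mathbf Z\mapsto\big(Z_0,(Z_{j+1}-\Phi_\delta Z_j)_{j<J}\big)
\]
is triangular with determinant $1$. In the new variables $D\Fc$ is block triangular, and it follows that
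\[
|\det D\Gamma^u(Z_0)|=|\det D\Fc(\mathbf Z)|,\qquad|\det D\Gamma^0(Z_0')|=|\det D\Fc(\mathbf Z')|.
\]
In particular $\Gamma^0$ is locally invertible at $Z_0'$. By the uniqueness in \eqref{eq.shadow}, $\Theta$ agrees with $(\Gamma^0)^{-1}\circ\Gamma^u$ at the points of $\mathcal G$ near $Z_0$. Its Jacobian is therefore the ratio of the two determinants.

On the ball of radius $r$, any unit directional derivative of $\log|\det D\Fc|$ has the form $\operatorname{tr}(D\Fc^{-1}\,\partial D\Fc)$, and is bounded by $\Lambda^C$. By \eqref{eq.shadow}, the Jacobian is $1+O(\Lambda^C|u|)$.

\emph{The law.} The values of the density $c_Ne^{-|V|^2/2}$ at $Z_0$ and $Z_0'$ also have ratio $1+O(\Lambda^C|u|)$. Take $K_0$ so large that both errors are at most $1/\Lambda$. By injectivity and the change of variables formula, the image under $\Theta$ of the restriction of $\Pb_k$ to $\mathcal G$ is at most $(1+C/\Lambda)\Pb_k$. Its mass is at least $1-C/\Lambda$. This proves part (1), and completes the proof of Proposition \ref{prop.kick}. \qed

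\section{Proof of Theorem \ref{th1}}\label{sec.final}

Constants in this section may depend on $k$. We may assume $n\le\eps^{-1}$, since otherwise \eqref{eq.main} is trivial.

\medskip
\textbf{Part 1: Telescoping.} Define $\psi_{i,n}=\phi_{i,n}$ and, for $j<n$,
\[
\psi_{i,j}(z)=\phi_{i,j}(z)\,\bar\E_z\psi_{i,j+1}(\bar z(s)).
\]
Set $Y_{i,j}=\psi_{i,j}(z_i(js))\prod_{l<j}\phi_{i,l}(z_i(ls))$. The first term in \eqref{eq.main} is $\E_k\prod_iY_{i,n}$. The second equals $\E_k\prod_iY_{i,0}+O(\eps)$, because the initial tagged states are independent with law $\pi$ up to an error $O(\eps)$. Moreover,
\[
Y_{i,j+1}-Y_{i,j}=\prod_{l\le j}\phi_{i,l}(z_i(ls))\,\Big[\psi_{i,j+1}(z_i(js+s))-\bar\E_{z_i(js)}\psi_{i,j+1}(\bar z(s))\Big].
\]
Increasing the second index for one particle at a time, we are left with $kn$ terms of the form
\begin{equation}\label{eq.term}
\E_k\Big[(Y_{i,j+1}-Y_{i,j})\prod_{i'<i}Y_{i',j+1}\prod_{i'>i}Y_{i',j}\Big].
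\end{equation}

Relabel so that the distinguished particle is the first. Put $\phi_{i,l}=1$ for $l<0$, and use stationarity to move the time $js-\tau$ to $0$. Then \eqref{eq.term} becomes $\E_k[F_-F_+G]$, with the following factors:
\begin{itemize}
\item $G$ has the form \eqref{eq.G} and is evaluated on the first particle;
\item $F_-$ depends on the tagged states at times in $[-ns,0]$;
\item $F_+$ depends on the states of the particles $2,\dots,k$ at times in $(0,\tau+s]$.
\end{itemize}
Both $F_-$ and $F_+$ are bounded by $1$, and all observation times are multiples of $s$.

\medskip
\textbf{Part 2: Regularity.} Couple two linear Boltzmann processes so that they jump with the same $(\omega,w)$ at the minimum of their two rates. A joint jump replaces $v-v'$ by its projection on $\omega^\perp$, so it does not increase $|v-v'|$. A jump of only one process occurs at rate at most $C|v-v'|$.

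Thus, except with probability $Cn|v-v'|$, processes started at $z$ and $z'$ stay within $Cn|z-z'|$ of each other up to time $n$. It follows that $\psi_{i,j}$ and $z\mapsto\bar\E_z\psi_{i,j+1}(\bar z(s))$ have Lipschitz constants at most $Cn^2\eps^{-A}$. As a function of the sampled tagged paths with the supremum distance, $F_-F_+G$ then has Lipschitz constant at most $Cn^3\eps^{-A}\le\eps^{-A-4}$.

\medskip
\textbf{Part 3: Inserting the kick.} Take $\Lambda=\eps^{-(A+5)d}$, which satisfies $\Lambda\ge\eps^{-1}+\bar N$. Let $e_1$ be a unit vector, and put
\[
K=(A+5)dK_0+1,\qquad u_p=p\,\eps^Ke_1,\qquad1\le p\le p_*:=\lfloor\eps^{-1}\rfloor.
\]
Then $|u_p|\le\Lambda^{-K_0}$, and distinct kicks differ by at least $\eps^K$.

Apply Proposition \ref{prop.kick} to the orbit starting at time $-(n+1)s$, with the kick $u_p$ at time $0$. By Part 2,
\begin{equation}\label{eq.kicked}
\E_k[F_-F_+G]=\E_k\big[F_-F_+^{(p)}G^{(p)}\big]+O(\eps),
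\end{equation}
where the superscript denotes evaluation on the kicked orbit. We have evaluated $F_-$ on the orbit without the kick. This only changes its argument at time $0$, by $|u_p|$, and the resulting error is included in \eqref{eq.kicked}.

\medskip
\textbf{Part 4: Separating the tagged particles.} Let $(z_1,\dots,z_k,B)$ be the configuration at time $0$. Its law is within $O(\eps)$ of $\pi^{\otimes k}\otimes\Pb$.

Two independent states of law $\pi$ form a safe pair with speeds at most $6\sqrt\ell$, except with probability $C\lambda^d+\ell^C\eps^{d-1}$. Indeed, for given velocities of this size, the relative positions leading to a distance at most $2\eps$ before time $\ell$ fill a tube of volume at most $\ell^C\eps^{d-1}$. The kick changes the law of $z_1$ by $O(\eps)$. By Proposition \ref{prop.link}, for each $p$, no two of $z_1+u_p,z_2,\dots,z_k$ are linked in $B$ up to time $\tau+s$, except with probability $C\eps^{b/3}$.

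On this event, Lemma \ref{lem.super} gives $G^{(p)}=G(z_1+u_p;B)$. It also gives $F_+^{(p)}=\widehat F_+$, where $\widehat F_+$ is computed from the paths of the particles $z_i$, $i\ge2$, each added separately to $B$. The product $F_-\widehat F_+$ is bounded by $1$ and does not depend on $p$. Averaging \eqref{eq.kicked} over $p$ therefore yields
\[
\big|\E_k[F_-F_+G]\big|\le C\eps^{b/3}+\int\E\,\Big|\frac1{p_*}\sum_{p=1}^{p_*}G(z+u_p;B)\Big|\,\pi(dz).
\]

\medskip
\textbf{Part 5: Conclusion.} Apply the Cauchy--Schwarz inequality to the last term and expand the square. The diagonal terms contribute at most $4/p_*$. By Proposition \ref{prop.two}, the others contribute at most $\eps^{c_2}$. Hence each term \eqref{eq.term} is at most $C(\eps^{b/3}+\eps^{c_2/2})$ in modulus.

There are $kn$ such terms, so \eqref{eq.main} holds with $\theta=\min(b,c_2)/4$ once $\eps$ is small enough depending on $(d,A,k)$. This exponent depends only on $d$, and Theorem \ref{th1} is proved. \qed

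\end{document}
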